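\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\En{\mathcal{E}}
\def\H{\mathcal{H}}
\def\Sh{\mathcal{S}}
\def\V{\mathcal{V}}
\def\la{\lambda}
\def\e{\varepsilon}

\title{Periodic orbits and growth for irrational polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polygon has at least $T^{2-o(1)}$ families of periodic
billiard trajectories of length at most $T$ whenever its angles of the form
$\pi/2m$ make up more than a quarter of its angle sum. The remaining angles
are arbitrary. We also prove that in every polygon $T^{2+o(1)}$ beams of
length $T$ cover all but a vanishing part of the angle at a vertex.
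\end{abstract}
\maketitle

\section{Introduction}

A billiard trajectory in a simply connected polygon $Q\subset\R^2$ runs
straight through the interior, is reflected by the sides like a ray of light,
and stops if it reaches a vertex. The polygon is rational if all its angles
are rational multiples of $\pi$, and irrational otherwise.

How many trajectories close up? Periodic trajectories come in parallel
families. Let $P(T)$ be the number of maximal families of length at most $T$,
and let $N(T)$ be the number of generalized diagonals (trajectories from a
vertex to a vertex) of length at most $T$. Cassaigne, Hubert and Troubetzkoy
\cite{CHT} showed that the count of generalized diagonals determines the word
complexity of a convex table. For rational polygons Masur \cite{M1,M2} proved
that $P(T)$ and $N(T)$ lie between two positive multiples of $T^2$. In this
case there are also asymptotics in logarithmic mean \cite{EMM}, with explicit
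constants for several families of tables \cite{AEZ,A}.

Much less is known for irrational polygons. Katok proved that $N(T)$ is
subexponential \cite{K1} and conjectured that it is $O(T^{2+\e})$ \cite{K2}.
Scheglov obtained the bound $\exp(T^\e)$ for typical triangles \cite{S1}.
Gutkin and Rams obtained $T^{2+\e}$ for trajectories joining almost every pair
of points \cite{GR}, which gives no information at the vertices. To find
efficient bounds for $P(T)$ is Problem~11 in Gutkin's survey \cite{G}. The
existence of one periodic orbit in every polygon is the subject of a recent
preprint of Forni \cite{F2}, and right triangles are known to have many
\cite{CHK,Tr,S2}. The fastest growth for an irrational polygon that we know of
in the literature is due to Hooper \cite{H}, who constructed for each $k$ a
polygon with $P(T)\ge cT\log^kT$.

Our main theorem gives the exponent $2$. Call an angle \emph{even} if it
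equals $\pi/2m$ for an integer $m\ge1$.

\begin{theorem}\label{main}
If the even angles of $Q$ add up to more than a quarter of the angle sum of
$Q$, then there is a constant $C$ such that for all large $T$
$$P(T)\ \ge\ T^{\,2-C(\log\log T)^{-1/3}}.$$
\end{theorem}

There is no convexity, genericity or Diophantine assumption, and about half
of the angles can be irrational. If Katok's conjecture holds for $Q$, the
exponent is best possible.

\begin{corollary}\label{cor}
We have $P(T)\ge T^{2-o(1)}$ for every $n$-gon with at least $(n-1)/2$ right
angles, for every quadrilateral with a right angle and a second even angle,
and for every centrally symmetric hexagon.
\end{corollary}

Our second theorem holds for all polygons.

\begin{theorem}\label{beams}
Let $v$ be a vertex of a polygon $Q$ and let $0<\delta\le1$. For large $T$,
the set of directions at $v$ which are within $T^{-2-\delta}$ of a generalized
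diagonal of length at most $T$ leaving $v$ has measure at most
$C\delta^{-1}(\log\log T)^{-1/3}$, where $C$ depends only on $Q$.
\end{theorem}

The diagonals of length at most $T$ cut the angle at $v$ into beams. By the
theorem, all but a vanishing part of the angle is filled by $O(T^{2+\delta})$
of them. This is what Katok's conjecture predicts for a typical direction.

The proof of Theorem \ref{main} has an analytic part and a geometric part.
The first is a non-divergence estimate for Teichm\"uller discs, which also
gives Theorem \ref{beams}. It is weaker than the estimates of \cite{EM,MW},
but its constants do not depend on the genus, so it survives the approximation
of $Q$ by rational tables. The second follows the strategy of Eskin,
Kontsevich and Zorich \cite{EKZ}: a potential with a known drift is averaged
over circles in a Teichm\"uller disc, and a negative drift forces cylinders.
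In place of their determinant of the Laplacian we use the Liouville action
(compare \cite{ZT}), which we can estimate uniformly in the genus. The
cylinders we find are the ``pockets'' of \cite{AEZ}.

{\bf Remark:} our periodic families run along generalized diagonals which join
two even vertices, and for this mechanism a quarter is the right threshold. A
corner of the square, or an acute corner of the isosceles right triangle,
carries exactly a quarter of the angle sum, and no generalized diagonal joins
it to itself \cite{To}.

We do not know whether the bound in Theorem \ref{main} can be improved to
$cT^2$. The theorem also leaves open the borderline cases of quadrilaterals
with one right angle and triangles with an angle $\pi/4$.

\section{An analytic lemma}

Let $X$ be a closed half-translation surface. It is flat outside a finite
non-empty set $\Sigma$, with charts $z$ defined up to $z\mapsto\pm z+c$. The
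cone angle at $p\in\Sigma$ is $\Theta_p=(d_p+2)\pi$ with $d_p\ge-1$. Put
$\Theta=\sum\Theta_p$. We assume:
\begin{equation}\label{geom}
\begin{gathered}
\text{the discs of radius $1$ about $\Sigma$ are embedded and disjoint,}\\
\operatorname{area}(X)\le C_0\Theta .
\end{gathered}
\end{equation}
In this section $C$ denotes constants which depend only on $C_0$.

For $\la$ in the unit disc $\D$, let $X_\la$ be $X$ with the metric
$|dz+\la\,d\bar z|/\sqrt{1-|\la|^2}$. All these metrics have the same area
form. If $\la=-e^{2i\theta}\tanh t$, the direction $\theta$ is contracted by
the factor $e^{-t}$ and the perpendicular direction is expanded by $e^t$. Give
$\D$ the hyperbolic metric for which this point is at distance $t$ from $0$.
Starting from $X_\la$ instead of $X$ produces the same family, reparametrized
by an isometry of $\D$. We write $\E_{\la,t}$ for the mean over the circle of
radius $t$ about $\la$, and $\E_t=\E_{0,t}$.

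Fix $\la$ and let $d$ be the distance to $\Sigma$ in $X_\la$. An immersed open
disc is \emph{empty} if it misses $\Sigma$. For a direction $\phi$ at
$p\in\Sigma$, let $\rho(\phi)$ be the radius of the largest empty disc with
$p$ on its boundary and its centre in the direction $\phi$. Equivalently
\begin{equation}\label{rho}
\rho(\phi)=\min_\gamma\frac{|\gamma|}{2\cos\psi},
\end{equation}
where $\gamma$ runs over the saddle connections leaving $p$ at an angle
$\psi<\pi/2$ from $\phi$. In particular $\rho\le|\gamma|$ on the arc of
directions within $\pi/3$ of $\gamma$. The segments of length $\rho(\phi)$ in
the directions $\phi$ will be called \emph{rays}. They sweep out the Voronoi
cells of $\Sigma$.

We normalize $d\phi$ to be a probability measure, and in this section we
divide area by $\Theta$. In the polar coordinates $(\phi,r)$,
$0<r<\rho(\phi)$, we have $d=r$ and the area element is $r\,dr\,d\phi$. Hence
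$\int\rho^2d\phi\le2C_0$. Put
$$D(\la)=\int\log^+(1/\rho)\,d\phi .$$
If $\la$ is within distance $t$ of $0$, then $\rho\ge e^{-t}$ and so
$D(\la)\le t$. The goal of this section is to improve this on average.

\begin{theorem}\label{nondiv}
For all $t\ge2$ we have $\E_tD\le Ct(\log t)^{-1/3}$.
\end{theorem}

Let $\En_\la$ be the Dirichlet form of $X_\la$ and let $\|\cdot\|$ be the
$L^2$ norm. The first lemma rests on the isometry between the two
Cauchy--Riemann operators, which Forni \cite{F1} exploited on translation
surfaces, and on a Fourier argument in the manner of Guillemin and Kazhdan
\cite{GK}.

\begin{lemma}\label{avg}
Let $u_{\la'}\in H^1(X)$ be real functions depending continuously on the point
$\la'$ of the circle of radius $A$ about $\la$, and let $\bar u$ be their
mean. Then $\En_\la(\bar u)\le\E_{\la,A}\,\En_{\la'}(u_{\la'})$.
\end{lemma}

\begin{proof}
We may take $\la=0$ and $\la'=\varrho e^{i\omega}$. Then
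$$\En_{\la'}(u)=\frac4{1-\varrho^2}\,\|u_{\bar z}-\la'u_z\|^2 .$$
Write $u_{\la'}=\sum f_ke^{ik\omega}$, so that $f_0=\bar u$. By Stokes'
theorem $\|\partial_zf_k\|=\|\partial_{\bar z}f_k\|$. Call this number $a_k$.
The $k$th Fourier coefficient of
$\partial_{\bar z}u_{\la'}-\la'\partial_zu_{\la'}$ has norm
$c_k\ge a_k-\varrho a_{k-1}$. Since the $a_k$ are bounded,
$a_0\le\sum_{j\ge0}\varrho^jc_{-j}$. Hence
$a_0^2\le(1-\varrho^2)^{-1}\sum c_k^2$, which is the assertion.
\end{proof}

Fix a large $t$ and put $A=\lfloor\frac14\log t\rfloor$ and $R=tA^{-1/3}$. Let
$\H$ be the space of real $H^1$ functions which are constant on the disc of
radius $e^{-4t}$ in $X_0$ about each point of $\Sigma$. For $u\in\H$ and
$s\ge0$ put
$$\langle u\rangle=\sum_p\frac{\Theta_p}{\Theta}\,u(p),\qquad
J_{\la,s}(u)=2\langle u\rangle-\En_\la(u)-e^{2s}\|u\|^2 .$$
Let $G(\la,s)$ be the maximum of $J_{\la,s}$ on $\H$. It is attained at a
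unique function $u_{\la,s}$, which depends continuously on $\la$. This
function is non-negative, since $J_{\la,s}(|u|)\ge J_{\la,s}(u)$. We need four
properties of $G$.

\smallskip
(a) \emph{$G(\cdot,s)$ is superharmonic.} Test $J_{\la,s}$ with the mean of
the $u_{\la',s}$ over a circle about $\la$, and use Lemma \ref{avg}.

\smallskip
(b) \emph{If $s'=s+1$ and $w=u_{\la,s}-u_{\la,s'}$, then}
$$\En_\la(w)+e^{2s}\|w\|^2+(e^{2s'}-e^{2s})\|u_{\la,s'}\|^2
=G(\la,s)-G(\la,s').$$
Indeed the first two terms equal $J_{\la,s}(u_{\la,s})-J_{\la,s}(u_{\la,s'})$,
and the third equals $J_{\la,s}(u_{\la,s'})-J_{\la,s'}(u_{\la,s'})$.

\smallskip
(c) \emph{$G(0,s)\le4t-s+C$ for $0\le s\le t$.} In $X_0$ every ray has length
at least $1$. On a given ray choose $r_1\in[e^{-s}/2,e^{-s}]$ with
$u(r_1)^2\le Ce^{2s}\int u^2r\,dr$. Then
$$2u(p)\le2u(r_1)+2\Big((4t-s)\int u_r^2\,r\,dr\Big)^{1/2}
\le C+4t-s+\int(u_r^2+e^{2s}u^2)\,r\,dr .$$
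Now integrate over $\phi$.

\smallskip
(d) \emph{If $\la$ is within distance $t$ of $0$ and $0\le s\le t$, then}
$$G(\la,s)\ge3t-s+\max(D(\la)-s,0)-C .$$
Test with $\ell=\log^+\big(e^{-s}/\max(d,e^{-3t})\big)$, which lies in $\H$.
We have $\langle\ell\rangle=3t-s$, $e^s\|\ell\|\le C$, and
$\En_\la(\ell)=3t-s-\int\log^+(e^{-s}/\rho)\,d\phi$.

\smallskip
By (c) and (d) it is enough to show that the circle means of $G$ decrease at
almost unit speed. This is the content of the next lemma. Put
$$\Delta_j(\la,s)=G(\la,s+j)-G(\la,s+j+1),\qquad
W=\Delta_{A-1}+\sum_{j=0}^{A-1}e^{-j/2}\Delta_j ,$$
and let $\eta(\la,s)$ be the measure of the set of directions with
$e^{-s-A}<\rho<e^{4A-s}$ in $X_\la$.

\begin{lemma}\label{step}
If $\la$ is within distance $t-A$ of $0$ and $0\le s\le R$, then
$$G(\la,s)\ge\E_{\la,A}G(\cdot,s)+A-C
-C\,\E_{\la,A}\sqrt{\big(A+e^{2A}\eta(\la,s)\big)\,W(\cdot,s)} .$$
\end{lemma}

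\begin{proof}
Lengths and angles are measured in $X_\la$. Let $\bar u=\E_{\la,A}u_{\cdot,s}$.
Then $\bar u\ge0$, and $J_{\la,s}(\bar u)\ge\E_{\la,A}G(\cdot,s)$ by Lemma
\ref{avg}. Put $r_0=e^{-s-A}$. For $a\in[r_0,2r_0]$ the function
$\ell=\log^+(e^{-s}/\max(d,a))$ lies in $\H$, and
$$\langle\ell\rangle\ge A-1,\qquad \En_\la(\ell)\le A,\qquad e^s\|\ell\|\le C .$$
Integrating along rays and using $\bar u\ge0$, we bound the cross term by
$$\En_\la(\bar u,\ell)\le\int_{\rho>a}\bar u(\phi,a)\,d\phi .$$
We expand $J_{\la,s}(\bar u+\ell)$ and average over $a$. With
$\Sh=\{r_0\le d\le2r_0\}$ this gives
\begin{equation}\label{gain}
G(\la,s)\ge\E_{\la,A}G(\cdot,s)+A-C-Ce^s\|\bar u\|-2r_0^{-2}\int_\Sh\bar u .
\end{equation}

Fix $\la'$ on the circle of radius $A$ about $\la$, and let $\theta$ be the
direction which it contracts. Write
$$u_{\la',s}=u_*+\sum_{j=0}^{A-1}w_j,\qquad u_*=u_{\la',s+A},\qquad
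w_j=u_{\la',s+j}-u_{\la',s+j+1}.$$
By (b), with $\Delta_j$ and $W$ evaluated at $(\la',s)$,
\begin{equation}\label{wj}
\En_{\la'}(w_j)\le\Delta_j,\qquad\|w_j\|\le e^{-s-j}\Delta_j^{1/2},\qquad
\|u_*\|\le Cr_0\Delta_{A-1}^{1/2}.
\end{equation}
Since $\Sh$ has area at most $Cr_0^2$, both $e^s\|u_{\la',s}\|$ and
$r_0^{-2}\int_\Sh u_*$ are at most $C\sqrt W$. It remains to estimate
$r_0^{-2}\int_\Sh|w_j|$.

Let $\psi\in[0,\pi/2]$ be the angle between $\phi$ and the lines of direction
$\theta$. Call $\phi$ \emph{good} if $\rho(\phi)\ge e^{4A-s}$ and
$\cos\psi\ge e^{-2A}$. The other directions whose rays reach $\Sh$ have
measure at most $\eta+Ce^{-2A}$. By the Cauchy--Schwarz inequality and
\eqref{wj}, they contribute at most
\begin{equation}\label{bad}
C(\eta+e^{-2A})^{1/2}\,\|w_j\|/r_0\le C(1+e^{2A}\eta)^{1/2}e^{-j}\Delta_j^{1/2}.
\end{equation}

Now fix $r\in[r_0,2r_0]$. For good $\phi$, draw from the point $(\phi,r)$ the
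segment of length $H=e^{A-s}$ in the direction $\pm\theta$, with the sign
chosen so that it makes the angle $\psi$ with the ray. The point
$(\phi,R_1)$, where $R_1=e^{4A-s}$, is the centre of an empty disc of radius
$R_1$. Since $H<2(R_1-r)\cos\psi$, every point of the segment other than the
first is at distance less than $R_1-r$ from this centre. So $d>r$ at all these
points. Consequently a point of $X$ lies on at most two of the segments, one
for each orientation: the initial point is found by going back until $d=r$.
The segments sweep out area with Jacobian $r\cos\psi$. We apply the inequality
$w(0)^2\le H^{-1}\int_0^Hw^2+2\int_0^H|ww'|$ on each segment. The derivative
of $w$ in the direction $\theta$ has norm at most $e^{-A}\En_{\la'}(w)^{1/2}$,
so we obtain
$$\int_{\rm good}w_j(\phi,r)^2\cos\psi\,d\phi
\le2e^{2s}\|w_j\|^2+4e^s\|w_j\|\,\En_{\la'}(w_j)^{1/2}\le6e^{-j}\Delta_j .$$
The directions at each point of $\Sigma$ cover $\R/\pi\mathbb Z$ evenly, hence
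$\int_{\rm good}d\phi/\cos\psi\le CA$. By Cauchy--Schwarz the good directions
contribute at most $C(Ae^{-j}\Delta_j)^{1/2}$ to $r_0^{-2}\int_\Sh|w_j|$. We
add \eqref{bad}, sum over $j$, average over $\la'$, and insert the result in
\eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondiv}]
We may assume that $t$ is large. Put $g(\tau,s)=\E_\tau G(\cdot,s)$. By (a)
this is non-increasing in $\tau$. Let $\tau\le t-A$. We average Lemma
\ref{step} over $\la$ on the circle of radius $\tau$ about $0$, and over
$s\in[0,R]$. The resulting distribution of $\la'$ is rotation invariant and
lies within distance $\tau+A$ of $0$. So the mean of $G(\la',s)$ over $\la'$
is at least $g(\tau+A,s)$.

For each $\la$ we have $\int_0^R\eta\,ds\le5A$. Since $G$ decreases in $s$,
$$\int_0^R\Delta_j(\la',s)\,ds\le G(\la',0)-G(\la',R+A)\qquad(0\le j<A).$$
By (a), (c) and (d), the mean of the right side over $\la'$ is at most $Ct$.
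So $W$ has mean at most $Ct/R$. As $e^{2A}\le R$, the Cauchy--Schwarz
inequality bounds the mean of the error in Lemma \ref{step} by
$C\sqrt{At/R}=CA^{2/3}$. Therefore
$$\frac1R\int_0^R\big(g(\tau,s)-g(\tau+A,s)\big)\,ds\ge A-CA^{2/3}.$$
Summing over $\tau=0,A,2A,\dots$ gives
$$\frac1R\int_0^R\big(g(0,s)-g(t,s)\big)\,ds\ge t-CtA^{-1/3}.$$
By (c) and (d) the left side is at most $t+R+C-\E_tD$. Hence
$\E_tD\le CtA^{-1/3}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Gluing two copies of $Q$ along their boundaries gives a flat sphere whose cone
angles are twice the angles of $Q$. Its geodesics project to billiard
trajectories. We prove the following statement about flat spheres.

\begin{proposition}\label{sphere}
Let $M$ be a flat sphere with a cone angle outside $\pi\mathbb Q$. Let $\V$ be
a set of cone points, each with an angle of the form $\pi/m$. Suppose that
these angles add up to more than a quarter of the sum of all the cone angles.
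Then for large $T$ at least $T^{2-C(\log\log T)^{-1/3}}$ saddle connections of
length at most $T$ have both ends in $\V$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Rational polygons are covered by \cite{M1}. Let $Q$ be irrational, and let $M$
be its double. A cone of angle $\pi/m$ is covered by $\R^2/\pm1$, so a
geodesic passing close to its apex returns parallel to itself. Thus a saddle
connection $\gamma$ with both ends in $\V$ is bordered by a cylinder of closed
geodesics of length at most $2|\gamma|$. One boundary component of the
cylinder runs back and forth along $\gamma$. So each cylinder arises from at
most two saddle connections, and each billiard family comes from at most two
cylinders. This proves the theorem, and with it the first two cases of the
corollary.

The double of a centrally symmetric hexagon has an involution which acts as
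the central symmetry on each face. The quotient is a flat sphere of total
angle $6\pi$, in which the two centres have angle $\pi$. We take them as $\V$.
A saddle connection with both ends in $\V$ lifts to a closed geodesic of twice
its length. The involution exchanges the two sides of this geodesic, so it is
the central curve of its cylinder. Distinct saddle connections therefore give
distinct cylinders.
\end{proof}

\subsection{Finite models}\label{models}

At least two cone angles of $M$ are irrational multiples of $\pi$, so at least
two cone points lie outside $\V$. Suppose that there are exactly two, and that
all the angles in $\V$ equal $\pi$. We then replace $M$ by its double cover
branched at these two points, and mark one regular point as a cone point of
angle $2\pi$. Now $\V$ has $r\ge2$ points and the total angle is $(2r+2)\pi$,
so the hypothesis still holds. It suffices to prove the proposition for the
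new surface.

Give each point of $\V$ of angle $\pi/m$ the order $m$, and give the other
cone points the order $7$. After the above replacement this orbifold is always
hyperbolic. Let $h_M$ be its hyperbolic metric.

The surface $M$ is the Riemann sphere with a metric
$c\prod|w-w_i|^{\theta_i/2\pi-1}|dw|$, where the $\theta_i$ are the cone
angles \cite{Tro}. We scale it so that the discs of radius $2$ about the cone
points are embedded and disjoint. Let $M'$ be obtained by replacing the
$\theta_i$ outside $\V$ by nearby rational multiples $\theta_i'$ of $\pi$ with
the same sum. Choose a large integer $n$ such that all the numbers
$n\pi/\theta_i'$ are integers, and use these numbers as orders in place of
$7$. The holonomy of $M'$ modulo $\pm1$ is a homomorphism from the fundamental
group of the new orbifold to a finite group. By Selberg's lemma the orbifold
has a finite cover $X$ which is a closed surface, of genus at least $2$, on
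which this homomorphism is trivial.

Thus $X$ is a half-translation surface. It satisfies \eqref{geom} with $C_0$
depending only on $M$. Its set $\Sigma$ consists of \emph{poles} of angle
$\pi$, lying over $\V$, and \emph{zeros} of angle $n\pi$. The poles carry the
fraction $\frac14+c_0$ of $\Theta$, where $c_0>0$ depends only on $M$. From
now on constants depend only on $M$ unless we say otherwise.

\subsection{The Liouville action}

Let $Y$ be any closed half-translation surface of genus at least $2$. In this
subsection area is not normalized. Put
$$b_p=\frac{d_p}{d_p+2},\qquad\kappa=\sum_{p\in\Sigma}\frac{d_p(d_p+4)}{d_p+2}.$$
The second expression is the one which appears in \cite{EKZ}. Write the
hyperbolic metric of the Riemann surface $Y_\la$ as $e^{2u}$ times the flat
metric. Then $\Delta u=e^{2u}$ away from $\Sigma$, and
$\int e^{2u}=\pi\sum d_p$. At distance $r$ from $p$ we have
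$u=b_p\log(1/r)+u_p+o(1)$ for a constant $u_p$.

Let $v$ be a function such that $v-u$ is continuous and has finite Dirichlet
integral. Define $v_p$ in the same way, and put
$$I_\la(v)=\lim_{\e\to0}\Big(\frac12\int_{d>\e}|\nabla v|^2
-\frac12\sum_pb_p^2\Theta_p\log\frac1\e\Big)
+\frac12\int e^{2v}-\sum_pb_p\Theta_pv_p .$$
Green's formula gives
$$I_\la(u+w)-I_\la(u)=\frac12\int|\nabla w|^2+\frac12\int e^{2u}(e^{2w}-1-2w)\ge0 .$$
So $u$ is the minimizer. By Green's formula again, the minimum is
\begin{equation}\label{action}
I(\la)=-\frac12\int ue^{2u}-\frac\pi2\sum_pd_pu_p+\frac\pi2\sum_pd_p .
\end{equation}

We use the following theorem of Wolpert \cite{W}; see also \cite{Sch}. In a
holomorphic family of closed Riemann surfaces of genus at least $2$, the
hyperbolic metrics of the fibres define a smooth metric on the relative
canonical bundle $K$, whose Chern form $\Omega$ is semipositive on the total
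space.

\begin{lemma}\label{drift}
For all $\la$ and $L$ we have
$\E_{\la,L}I\le I(\la)+\frac\pi2\kappa\log\cosh L$.
\end{lemma}

\begin{proof}
We may take the centre to be $0$. The $Y_\la$ form a holomorphic family over
$\D$, in which the points of $\Sigma$ are disjoint holomorphic sections $Z_p$.
The differentials $q=(dz+\la\,d\bar z)^2$ form a meromorphic section of $K^2$
with divisor $\sum d_pZ_p$. The leading coefficient $a_p$ of $q$ along $Z_p$
is a nowhere vanishing holomorphic section of $K^{d_p+2}|_{Z_p}$. With
$dd^c=\frac i\pi\partial\bar\partial$, the Poincar\'e--Lelong formula gives
$$dd^c\log\|q\|=\sum_pd_p[Z_p]-2\Omega,\qquad
dd^c\log\|a_p\|=-(d_p+2)\,\Omega|_{Z_p}.$$
Multiply the first identity by $\Omega$ and integrate over the fibres. We find
that the function
$$\Phi(\la)=\int_{Y_\la}\log\|q\|\,\Omega+\sum_p\frac{d_p}{d_p+2}\log\|a_p\|$$
satisfies $dd^c\Phi=-2\int_{\rm fibre}\Omega^2\le0$. So $\Phi$ is
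superharmonic.

Let $\tilde u$ and $\tilde I$ be defined like $u$ and $I$, but with the metric
$|dz+\la\,d\bar z|$. Then $\|q\|=e^{-2\tilde u}$, and on a fibre $\Omega$ is
the hyperbolic area divided by $2\pi$. In a local coordinate $\xi$ with
$q=a\xi^{d_p}d\xi^2$, the flat distance to $p$ is
$2|a|^{1/2}|\xi|^{(d_p+2)/2}/(d_p+2)$. It follows that
$\log\|a_p\|+(d_p+2)\tilde u_p$ depends only on $d_p$. By \eqref{action},
$\tilde I-\frac\pi2\Phi$ is constant.

On the circle $|\la|=\tanh L$, the metric of $Y_\la$ is $k=\cosh L$ times
$|dz+\la\,d\bar z|$. So $u=\tilde u-\log k$ and
$u_p=\tilde u_p-(1-b_p)\log k$. By \eqref{action},
$I=\tilde I+\frac\pi2\kappa\log k$ on this circle.
\end{proof}

To estimate $I$ we integrate along rays. If $f$ is a function of
$y=\log(1/r)\in[y_0,\infty)$ and $f-by\to f_p$, then
\begin{multline}\label{radial}
\lim_{y_1\to\infty}\Big(\frac12\int_{y_0}^{y_1}f'^2dy-\frac12b^2y_1\Big)-bf_p\\
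=\frac12\int_{y_0}^\infty(f'-b)^2dy-bf(y_0)+\frac12b^2y_0 .
\end{multline}

\subsection{Active poles}

We return to $X$. Fix $t\ge L\ge1$ and a point $\la$ within distance $t$ of
$0$. Call a pole $p$ \emph{active} if, for some $\la'$ within distance $L$ of
$\la$ and some direction at $p$, the minimum \eqref{rho} in $X_{\la'}$ is
attained by a saddle connection which ends at a pole. Let $\beta(\la)$ be the
proportion of poles which are active.

For a pole $p$, let $r_p$ be the minimum of $1$ and of the values of $\rho$ at
$p$. If $r_p<1$, then a saddle connection of length $2r_p$ leaves $p$, so
$\rho\le2r_p$ on two thirds of the directions at $p$. Hence
\begin{equation}\label{rp}
\text{the mean of $\log(1/r_p)$ over the poles is at most $C(1+D)$.}
\end{equation}

\begin{lemma}\label{active}
If $M'$ is close enough to $M$ and $n$ is large enough, both depending on $t$,
then
$$\beta(\la)\ge\frac43c_0-\frac CL\big(1+D(\la)+\E_{\la,L}D\big).$$
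\end{lemma}

\begin{proof}
By Selberg's lemma there is a finite cover $Y\to X$ which has local degree $2$
at every point above an active pole and is unbranched elsewhere. Give $Y$ the
preimage of $\Sigma$ as its marked set, and write $\Theta$ for its total
angle. The function $D$ is the same for $Y$ and $X$. The active poles have
become regular points, with $b_p=0$. The remaining poles have $b_p=-1$ and
contribute $-3$ to $\kappa$. The zeros have $b_p=b=1-2/n$ and contribute at
most $n$. Hence
\begin{equation}\label{kappa}
\frac{\pi\kappa}\Theta\le\frac34-c_0-3(1-\beta)\Big(\frac14+c_0\Big)
\le3\beta-4c_0 .
\end{equation}

\emph{Upper bound at $\la$.} Let $d_Z$ be the distance to the zeros. Put
$F(y)=by-\log(1+\min(y,n))$ for $y\ge0$, and $F(y)=0$ for $y\le0$. Then
$|F'|\le1$, and
$$\int_0^\infty(F'-b)^2dy\le1,\qquad\int_0^\infty e^{2F-2y}dy\le2 .$$
We test $I_\la$ with
$$v=F\big(\log(1/d_Z)\big)-\sum_p\log^+\frac{r_p}{\operatorname{dist}(\cdot,p)},$$
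where the sum is over the poles of $Y$. The Voronoi cells of the set of zeros
are subsets of cones. By \eqref{radial} and \eqref{geom}, the first term of
$v$ contributes at most $C\Theta$. The terms of the sum are supported in
disjoint discs on which $d_Z\ge r_p$, and they only decrease $e^{2v}$. For
each of them the regularized Dirichlet integral is non-positive, the cross
term with the first term of $v$ is at most $C$, and $v_p\le2\log(1/r_p)$. By
\eqref{rp},
\begin{equation}\label{upper}
I(\la)\le C\Theta\,(1+D(\la)).
\end{equation}

\emph{Lower bound at a point $\la'$ at distance $L$ from $\la$.} In
$I_{\la'}(u)$ we discard the exponential term and the angular derivative, and
we apply \eqref{radial} on each ray. Let $x(\phi)$ be the endpoint of the ray
and $b_\phi$ the value of $b_p$ at its origin. We get
\begin{equation}\label{rays}
\frac{I(\la')}\Theta\ge\int\Big(-b_\phi\,u(x(\phi))
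+\frac12b_\phi^2\log\frac1{\rho(\phi)}\Big)\,d\phi .
\end{equation}
Rays from regular points contribute nothing. Consider a ray from a pole of
$Y$. This pole is not active, so the minimum \eqref{rho} is attained by a
saddle connection $\gamma$ which ends at a zero. Reflection in the
perpendicular bisector of $\gamma$ takes our ray to a ray from that zero, with
the same length and the same endpoint. Off a null set this matching is
injective and preserves $d\phi$. A matched pair contributes
$$\frac2n\,u(x)+\frac{1+b^2}2\log\frac1\rho\ \ge\ \frac2n\,u(x)-\log^+\rho .$$
The endpoint of any ray is the centre of an empty disc of radius $\rho$, so
$u(x)\le\log(2/\rho)$ by the Schwarz lemma. Hence an unmatched ray from a zero
contributes at least $-\log2-\log^+(1/\rho)$.

We claim that $u(x)\ge-C(t)$ at all endpoints, where $C(t)$ does not depend on
$M'$, $n$ or $Y$. By the Ahlfors--Schwarz lemma, the hyperbolic metric of
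$Y_0$ dominates the pull-back of $h_M$. An endpoint $x$ is at distance at
least $e^{-4t}$ from $\Sigma$ in $Y_0$. So the flat coordinate centred at $x$
is defined, and bounded by $1$, on a hyperbolic disc of some radius $c(t)>0$
about $x$ in the universal cover of $Y_0$. The identity $Y_0\to Y_{\la'}$ is
$e^{4t}$-quasiconformal. By Mori's theorem \cite{Ah}, our disc contains a
hyperbolic disc of some radius $c'(t)>0$ about $x$ for $Y_{\la'}$. On it the
flat coordinate of $Y_{\la'}$ is holomorphic and bounded by $e^{2t}$. The
Schwarz lemma now proves the claim.

Take $n\ge C(t)$. Since $\int\log^+\rho\,d\phi\le C$, \eqref{rays} gives
\begin{equation}\label{lower}
I(\la')\ge-C\Theta\,(1+D(\la')).
\end{equation}
We insert \eqref{kappa}, \eqref{upper} and \eqref{lower} in Lemma \ref{drift}
and obtain
$$(4c_0-3\beta)\log\cosh L\le C\big(1+D(\la)+\E_{\la,L}D\big).$$
As $\log\cosh L\ge L/3$, the lemma follows.
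\end{proof}

\subsection{Counting}

We now prove Proposition \ref{sphere}. Let $t$ be large and put
$\sigma=t(\log t)^{-1/3}$. Theorem \ref{nondiv} and the trivial bound
$\E_\tau D\le\tau$ give $\E_\tau D\le C\sigma$ for all $\tau\le2t$. Take
$L=C_1\sigma$ with $C_1$ large. Then Lemma \ref{active} gives
$\E_t\beta\ge c_0$.

Write $\la(\tau,\theta)=-e^{2i\theta}\tanh\tau$. Choose $\theta\in[0,\pi)$ and
a pole $p$ of $X$ uniformly at random. With probability at least $c_0$, the
pole $p$ is active at $\la=\la(t,\theta)$. Let $0\le h\le t$. By Markov's
inequality, \eqref{geom} and \eqref{rp}, there is a constant $C_2$,
independent of $h$, such that with probability at least $c_0/2$ the pole is
active and also satisfies:
\begin{itemize}
\item[(i)] its Voronoi cell in $X_\la$ has area at most $C_2$;
\item[(ii)] $r_p\ge e^{-C_2\sigma}$, both at $\la(t,\theta)$ and at
$\la(t-h,\theta)$.
\end{itemize}

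Consider such a pair $(\theta,p)$. By \eqref{rho} the Voronoi cell, unfolded
about $p$, is convex. It contains a disc of radius $r_p$ about $p$. So (i) and
(ii) give $\rho\le Ce^{C_2\sigma}$ for all directions at $p$ in $X_\la$. Since
$p$ is active, there is a saddle connection $\gamma$ from $p$ to a pole which
is a chord of an empty disc, of radius $\rho'$ say, in some $X_{\la'}$ with
$\la'$ within distance $L$ of $\la$. In $X_\la$ this disc is an ellipse whose
radii of curvature are at least $\rho'e^{-3L}$. It therefore contains a disc
of that radius tangent to it at $p$, and so $\rho'\le Ce^{3L+C_2\sigma}$.
Hence $\gamma$ has length at most $\Lambda=e^{C_3\sigma}$ in $X_\la$, where
$C_3$ does not depend on $h$.

Let $|\gamma|$ and $\theta_\gamma$ be the length and the direction of $\gamma$
in $X_0$. We have shown that
$$|\gamma|\le\Lambda e^t,\qquad
|\gamma|\,|\sin(\theta-\theta_\gamma)|\le\Lambda e^{-t}.$$
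Now take $h=(C_2+C_3+1)\sigma$. If $|\gamma|\le e^{t-2h}$, then the length of
$\gamma$ at $\la(t-h,\theta)$ is at most
$e^{-h}+\Lambda e^{-h}<e^{-C_2\sigma}$, contrary to (ii). So
$|\gamma|>e^{t-2h}$, and
$$|\sin(\theta-\theta_\gamma)|\le\e:=\Lambda e^{2h-2t}.$$

For some pole $p$ the admissible $\theta$ have measure at least $c_0$. Hence
at least $c/\e$ such saddle connections leave $p$, in directions which are
pairwise at least $\e$ apart. We project them to $M'$. The projection has
bounded degree on the directions at $p$. After changing $c$, we obtain $c/\e$
saddle connections of $M'$ of length at most $\Lambda e^t$, with both ends in
$\V$, which leave one point in $\e$-separated directions. Each of them is a
chord of an immersed ellipse which has no cone point in its interior and whose
semi-axes lie in $[e^{-4t},e^{4t}]$.

Finally let $M'$ tend to $M$, with $t$ fixed. Along a subsequence the ellipses
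converge to immersed ellipses in $M$ with no cone points in their interiors.
The chords converge to chords with both ends in $\V$. Ellipses are strictly
convex, so these chords are saddle connections, and they are distinct because
their directions are $\e$-separated. Thus $M$ has at least $e^{2t-C\sigma}$
saddle connections of length at most $e^{t+C_3\sigma}$ with both ends in $\V$.
Choosing $t$ with $t+C_3\sigma=\log T$ completes the proof. \qed

\section{Proof of Theorem \ref{beams}}

Let $M$ be the double of $Q$, scaled as in Section \ref{models}. Let $M'$ be
obtained by replacing all its cone angles by nearby rational multiples of
$\pi$ with the same sum. The holonomy of $M'$ is finite, so $M'$ has a finite
branched cover $X$ which is a half-translation surface. With $\Sigma$ the
preimage of the cone points, $X$ satisfies \eqref{geom} with $C_0$ depending
only on $Q$.

The finitely many saddle connections of $M$ of length at most $T$ persist in
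$M'$, with nearly the same lengths and directions, when $M'$ is close to $M$.
Let $B$ be the set of directions at $\Sigma$ which are within $2T^{-2-\delta}$
of a saddle connection of $X$ of length at most $2T$. It is enough to bound
the normalized measure of $B$ independently of $M'$. We may assume that
$T^{\delta/4}\ge6$, since otherwise the assertion is trivial.

Put $t=(1+\delta/2)\log T$, fix $\theta\in[0,\pi)$, and let
$\la=\la(t,\theta)$. There are $\Theta/\pi$ directions at $\Sigma$ which are
parallel to $\theta$. They bisect disjoint sectors of angle $\pi$, and these
remain sectors of angle $\pi$ in $X_\la$. If one of these directions lies in
$B$, then its sector contains a saddle connection whose length in $X_\la$ is
at most
$$2Te^{-t}+4T^{-1-\delta}e^t=6T^{-\delta/2}\le T^{-\delta/4}.$$
By \eqref{rho}, $\rho\le T^{-\delta/4}$ on an arc of length $2\pi/3$ about
this saddle connection. No direction lies in more than two of the arcs
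obtained in this way. So the proportion of the directions parallel to $\theta$
which lie in $B$ is at most $CD(\la)/(\delta\log T)$. We average over $\theta$
and apply Theorem \ref{nondiv}. The measure of $B$ is at most
$$\frac{C\,\E_tD}{\delta\log T}\le\frac{C}{\delta\,(\log\log T)^{1/3}} .$$
This proves the theorem. \qed

\begin{thebibliography}{EMM}

\bibitem[Ah]{Ah} L.~Ahlfors, \emph{Lectures on quasiconformal mappings},
Van Nostrand, 1966.

\bibitem[Ap]{A} P.~Apisa, \emph{Billiards in right triangles and orbit closures
in genus zero strata}, arXiv:2110.07540.

\bibitem[AEZ]{AEZ} J.~Athreya, A.~Eskin and A.~Zorich, \emph{Right-angled
billiards and volumes of moduli spaces of quadratic differentials on
$\mathbb CP^1$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[CHT]{CHT} J.~Cassaigne, P.~Hubert and S.~Troubetzkoy,
\emph{Complexity and growth for polygonal billiards}, Ann. Inst. Fourier 52
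(2002).

\bibitem[CHK]{CHK} B.~Cipra, R.~Hanson and A.~Kolan, \emph{Periodic
trajectories in right-triangle billiards}, Phys. Rev. E 52 (1995).

\bibitem[EKZ]{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, \emph{Sum of Lyapunov
exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow},
Publ. Math. IH\'ES 120 (2014).

\bibitem[EM]{EM} A.~Eskin and H.~Masur, \emph{Asymptotic formulas on flat
surfaces}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation,
equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli
space}, Ann. of Math. 182 (2015).

\bibitem[F1]{F1} G.~Forni, \emph{Solutions of the cohomological equation for
area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146
(1997).

\bibitem[F2]{F2} G.~Forni, \emph{Existence of a periodic orbit for billiards in
polygons}, arXiv:2606.10102.

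\bibitem[GK]{GK} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral
results for negatively curved 2-manifolds}, Topology 19 (1980).

\bibitem[G]{G} E.~Gutkin, \emph{Billiard dynamics: an updated survey with the
emphasis on open problems}, Chaos 22 (2012).

\bibitem[GR]{GR} E.~Gutkin and M.~Rams, \emph{Growth rates for geometric
complexities and counting functions in polygonal billiards}, Ergodic Theory
Dynam. Systems 29 (2009).

\bibitem[H]{H} W.~P.~Hooper, \emph{Lower bounds on growth rates of periodic
billiard trajectories in some irrational polygons}, J. Mod. Dyn. 1 (2007).

\bibitem[K1]{K1} A.~Katok, \emph{The growth rate for the number of singular and
periodic orbits for a polygonal billiard}, Comm. Math. Phys. 111 (1987).

\bibitem[K2]{K2} A.~Katok, \emph{Five most resistant problems in dynamics},
lecture notes, 2004.

\bibitem[M1]{M1} H.~Masur, \emph{Lower bounds for the number of saddle
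connections and closed trajectories of a quadratic differential}, in
Holomorphic functions and moduli I, Springer, 1988.

\bibitem[M2]{M2} H.~Masur, \emph{The growth rate of trajectories of a quadratic
differential}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[MW]{MW} Y.~Minsky and B.~Weiss, \emph{Nondivergence of horocyclic
flows on moduli space}, J. Reine Angew. Math. 552 (2002).

\bibitem[S1]{S1} D.~Scheglov, \emph{Complexity growth of a typical triangular
billiard is weakly exponential}, arXiv:1208.4679.

\bibitem[S2]{S2} D.~Scheglov, \emph{Complexity lower bound for typical right
triangular billiards}, arXiv:2207.00910.

\bibitem[Sch]{Sch} G.~Schumacher, \emph{Positivity of relative canonical
bundles and applications}, Invent. Math. 190 (2012).

\bibitem[To]{To} G.~Tokarsky, \emph{Polygonal rooms not illuminable from every
point}, Amer. Math. Monthly 102 (1995).

\bibitem[Tr]{Tr} S.~Troubetzkoy, \emph{Periodic billiard orbits in right
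triangles}, Ann. Inst. Fourier 55 (2005).

\bibitem[Tro]{Tro} M.~Troyanov, \emph{Les surfaces euclidiennes \`a
singularit\'es coniques}, Enseign. Math. 32 (1986).

\bibitem[W]{W} S.~Wolpert, \emph{Chern forms and the Riemann tensor for the
moduli space of curves}, Invent. Math. 85 (1986).

\bibitem[ZT]{ZT} P.~Zograf and L.~Takhtadzhyan, \emph{On Liouville's equation,
accessory parameters, and the geometry of Teichm\"uller space for Riemann
surfaces of genus 0}, Math. USSR-Sb. 60 (1988).

\end{thebibliography}

\end{document}
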